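# Bernoulli percolation in arbitrary dimension: crossing estimates at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical Bernoulli bond percolation on $\mathbb Z^d$, with no restriction on $d\ge2$. We prove that, at every large scale $R$, a box of any fixed aspect ratio is crossed *in its long direction* with probability at least $(\log R)^{-C}$. The same holds for tubes of any shape. This is the Russo–Seymour–Welsh lower bound up to a power of a logarithm; we do not obtain a bound by a constant.

The proof rests on two inequalities, valid on every finite graph, which say that connection probabilities behave like a Green function: a *gluing inequality* and a *maximum principle*. Both come from a switching identity for depth-first search. Again up to logarithms, we deduce the pointwise bound $\|x\|^{1-d}$ for the critical two-point function, the Messager–Miracle-Solé inequality at criticality, and the bunkbed inequality.

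## 1 Introduction

### 1.1 Motivation

Critical percolation clusters are expected to take every macroscopic shape with positive probability. In the plane, this is the content of the Russo–Seymour–Welsh (RSW) theorem [Rus78, SW78], on which most of the two-dimensional theory is built. Its proof uses the fact that transversal paths must meet.

In higher dimension they need not meet. It is classical that a critical box $[0,R]\times[0,3R]^{d-1}$ is crossed in its short direction with probability bounded below (see [BCKS99]), but this gives no control on where the crossing goes. The absence of percolation at criticality [KN24, Gou26] and the polynomial decay of the one-arm probability [Fen26] have now been proved in every dimension. These results limit the size of critical clusters. Our subject is the complementary problem of making a cluster follow a prescribed route.

### 1.2 Definition of the model

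Let $G=(V,E)$ be a simple graph. Each edge $e$ is open with probability $p_e\in[0,1]$, independently of the others, and $\omega$ denotes the resulting configuration. For $U\subset V$, let $\tau_U(x,y)$ be the probability that an open path with all its vertices in $U$ joins $x$ to $y$. Thus $\tau_U(x,x)=1$ for $x\in U$, and $\tau_U(x,y)=0$ if $x\notin U$ or $y\notin U$. We set $\tau=\tau_V$ and, for $\mu:V\to[0,\infty)$,
$$\tau_U(x,\mu):=\sum_{g}\tau_U(x,g)\mu(g).$$

On $\mathbb Z^d$, all edges have the same parameter $p$. The critical point is $p_c$ and the susceptibility is $\chi=\chi(p)=\sum_x\tau(0,x)$. We write $\|\cdot\|$, $\|\cdot\|_1$ and $|\cdot|$ for the supremum, $\ell^1$ and Euclidean norms. Finally, $\Lambda_n=\{x:\|x\|\le n\}$ and $\partial\Lambda_n=\{x:\|x\|=n\}$.

### 1.3 Crossing probabilities in tubes

**Theorem 1.1 (Crossing estimates).** *Let $d\ge2$. Let $\Omega\subset\mathbb R^d$ be bounded, open and connected, and let $A,B\subset\Omega$ be open and non-empty. There exists $C=C(\Omega,A,B)$ such that, for all large $R$,*
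$$\mathbb P_{p_c}[RA\longleftrightarrow RB\text{ in }R\Omega]\ge(\log R)^{-C}.$$
*In particular, for $\rho\ge1$ and $R$ large, the box $[0,\rho R]\times[0,R]^{d-1}$ is crossed in the first direction with probability at least $(\log R)^{-C(d)\rho}$.*

To our knowledge, the best published bounds valid in all dimensions are negative powers of $R$. They follow from Harris' inequality and the point-to-point estimates of Cerf [Cer15] and van den Berg and Don [BD20].

Sharper results exist in particular settings. RSW estimates hold on slabs [NTW17, BS17]. For $d\ge11$, the lace expansion leads to precise connection estimates, also inside boxes [FH17, CH20]. For $d=3$, Guo, Li and Zeng [GLZ26] recently obtained quasi-multiplicativity and up-to-constant two-point estimates in boxes, using a lower bound on the one-arm probability that is specific to this dimension. None of these covers $4\le d\le10$. Our argument is the same in all dimensions and uses no hypothesis on the number of crossing clusters.

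### 1.4 Applications

The tools developed for Theorem 1.1 give two further results.

**Theorem 1.2 (Two-point function).** *Let $d\ge2$ and $p=p_c$. There exist $c,C>0$ such that*

1. $\tau_{\Lambda_{C\|x\|}}(0,x)\ge c\,\|x\|^{1-d}(\log\|x\|)^{-C}$ *whenever* $\|x\|\ge3$;
2. $\tau(0,z)\le C(\log\|z\|)^C\,\tau(0,x)$ *whenever* $\|z\|\ge3$ *and* $\|x\|_1\le\|z\|$.

The exponent $d-1$ should be compared with the exponent $d^2$ of [BD20], stated there for site percolation. For the Ising model, the second item holds with constant $1$ by the inequality of Messager and Miracle-Solé [MM77].

The *bunkbed* over $G$ consists of two copies $V\times\{0\}$ and $V\times\{1\}$ of $G$, with the same edge parameters, and of edges $x_0x_1$ with arbitrary parameters. Kasteleyn conjectured that $\tau(a_0,b_0)\ge\tau(a_0,b_1)$. Gladkov, Pak and Zimin [GPZ25] disproved this. We show that it never fails by much.

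**Theorem 1.3 (Bunkbed inequality).** *There is an absolute constant $c>0$ such that, for every finite graph, if $m=\tau(a_0,b_1)>0$ then*
$$\tau(a_0,b_0)\ge c\,m\,\log^{-4}(2|V|/m).$$

### 1.5 Idea of the proof of the main theorem

A random walk follows a tube with positive probability if its steps are comparable to the width of the tube. We wish to use open connections as steps. Harris' inequality concatenates two connections at a given vertex, but summing over this vertex counts the same configuration many times. The first proposition controls this overcounting.

**Proposition 1.4 (Gluing).** *There is an absolute constant $C_1\ge1$ such that, for every finite graph, every $h:V\to[0,\infty)$ and all $a,b\in V$,*
$$\Big(\sum_y\tau(a,y)h(y)\tau(y,b)\Big)^2\le C_1\,\tau(a,b)\sum_{x,y}\tau(a,x)h(x)\tau(x,y)h(y)\tau(y,b).$$

For a Green function, this is the second moment inequality for an occupation time. For the Ising model, similar bounds come from the switching lemma for random currents; see [AD21, Appendix A]. We will construct an occupation time for percolation.

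Each gluing divides the first moment by the susceptibility. We therefore need steps of macroscopic size that carry a substantial part of $\chi$.

**Proposition 1.5 (First moment).** *Set $K=16d$. There exists $C_2=C_2(d)$ such that, for every large $n$, some $p<p_c$ satisfies*
$$\sum_{\|x\|>n}\tau_{\Lambda_{Kn}}(0,x)\ge(\log n)^{-C_2}\chi(p).$$

The danger is that $\chi$ could be dominated by small dense clusters, with long connections going through thin ones. This is excluded by the next inequality.

**Proposition 1.6 (Maximum principle).** *There is an absolute constant $c_3>0$ with the following property. On a finite graph, let $a,b\in V$, $S\subset V$ and $\mu:V\to[0,\infty)$ satisfy $\tau(y,b)\le\tau(y,\mu)$ for all $y\in S$. If $0<m\le\tau(a,b)-\tau_{V\setminus S}(a,b)$, then*
$$\tau(a,\mu)\ge c_3\,m\,\log^{-4}(2|V|/m).$$

The closest earlier statement is the Kozma–Nitzan inequality [KN24, Gou26], which bounds $\tau(a,g)$ below by $\mathbb P[a\leftrightarrow S]\min_{y\in S}\tau(y,g)$. That bound pays for the full cost of connecting one vertex of $S$ to $g$. Proposition 1.6 involves only the ratio of two connection probabilities on $S$. We do not use the Kozma–Nitzan inequality.

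We also need two elementary lemmas. Set $K'=d^{3/2}K^2$.

**Lemma 1.7.** *Let $(X_j)$ be a random walk whose step law is supported on $\Lambda_{Kn}\setminus\Lambda_n$ and invariant under signed permutations of the coordinates. Let $q_0,\dots,q_k\in\mathbb R^d$ satisfy $|q_{j+1}-q_j|\le n/(2\sqrt d)$. If $|X_0-q_0|\le2K'n$, then $|X_j-q_j|\le2K'n$ for all $j\le k$ with probability at least $(2^dd!)^{-k}$.*

**Lemma 1.8.** *On a finite graph, suppose that $\sum_{x,y\in V}\tau(x,y)\le W$ and $\sum_{x\in A,y\in B}\tau(x,y)\ge\sigma W$. Then $\mathbb P[A\leftrightarrow B]\ge\sigma^4/148$.*

**Proof of Theorem 1.1.** Fix a polygonal path in $\Omega$ from a point of $A$ to a point of $B$. Choose $\varepsilon>0$ so that the closed $3K'\varepsilon$-neighbourhoods of the path and of its two endpoints lie in $\Omega$, $A$ and $B$, respectively. Set $n=\lfloor\varepsilon R\rfloor$ and $D=R\Omega\cap\mathbb Z^d$. Mark points $q_0,\dots,q_k$ along the dilated path, from one endpoint to the other, spaced as in Lemma 1.7. We can take $k\ge2$ independent of $R$.

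Let $p$ be given by Proposition 1.5 and set $\theta=(\log n)^{-C_2}$. Let $\kappa$ be the probability measure proportional to $\tau_{\Lambda_{Kn}}(0,x)\mathbf 1_{\|x\|>n}$. The matrix $T=(\tau_D(x,y)/\chi)_{x,y\in D}$ is symmetric and non-negative, with row sums at most $1$. Its operator norm is therefore at most $1$. Define
$$s_j:=\frac1{|D|}\sum_{x\in RA,\ y\in RB}T^j(x,y)\le1.$$

If $|x-q_j|\le2K'n$, then $x+\Lambda_{Kn}\subset D$, so $T(x,x+y)\ge\theta\kappa(y)$ for all $y\in\Lambda_{Kn}$. Applying Lemma 1.7 to each starting point within distance $2K'n$ of $q_0$ gives $s_k\ge c\,\theta^k$, with $c$ independent of $R$.

Proposition 1.4 with $h=1$ reads $T^2(x,y)^2\le C_1T(x,y)T^3(x,y)$. We sum against the non-negative function $\mathbf 1_{RA}(x)\,(T^{j-1}\mathbf 1_{RB})(y)$ and use Cauchy–Schwarz to get
$$s_{j+1}^2\le C_1s_js_{j+2}\qquad(j\ge1).$$
Since $s_k>0$, all the $s_j$ are positive, and $C_1^{j^2/2}s_j$ is log-convex. Hence
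$$s_k^2\le C_1^{(k-1)^2}s_1s_{2k-1}\le C_1^{(k-1)^2}s_1,$$
so that $s_1\ge c'\theta^{2k}$.

Lemma 1.8 in $D$, with $W=\chi|D|$, shows that $RA$ is connected to $RB$ in $D$ with probability at least $c''\theta^{8k}$. This holds at $p$, and therefore at $p_c$.

For the box, take $\Omega=(-1,\rho+1)\times(0,1)^{d-1}$, and let $A$ and $B$ be its two extreme unit cubes. Then $\varepsilon$ can be chosen to depend on $d$ only, and $k\le C(d)\rho$. $\square$

### 1.6 Origin of the logarithms

The uniform RSW bound remains open in general dimension. All our logarithms come from Proposition 1.6. A positive answer to the following question would, with the rest of the proof unchanged, replace $(\log R)^{-C}$ by a constant.

**Question 1.** *Does Proposition 1.6 hold without the logarithmic factor?*

### 1.7 Organisation of the paper

Section 2 collects standard facts and proves Lemmas 1.7 and 1.8. Propositions 1.4, 1.6 and 1.5 are proved in Sections 3, 4 and 5, respectively. Theorems 1.2 and 1.3 are proved in Section 6.

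**Convention regarding constants.** Numbered constants are fixed once and for all. The constants $c,C$ may change from line to line. They are absolute in Section 4, and may depend on $d$ when we work on $\mathbb Z^d$.

## 2 Background

### 2.1 Known results

We use the Harris and BK inequalities, for which we refer to [Gri99], and the following facts.

1. *Three-point inequality* [Gla24, Theorem 1.1]. On any graph,
$$\mathbb P[x\leftrightarrow y\leftrightarrow z]^2\le8\,\tau(x,y)\tau(y,z)\tau(z,x).\tag{2.1}$$

2. *Sharpness* [Gri99]. On $\mathbb Z^d$, $\chi$ and $\tau(0,x)$ are finite and continuous on $[0,p_c)$, and $\chi(p)\to\infty$ as $p\uparrow p_c$. Also $p_c\ge1/(2d)$.

3. *Boundary sums* [DT16]. Let $\varphi_p(r)=p\sum\tau_{\Lambda_r}(0,y)$, the sum being over edges $yy'$ with $y\in\Lambda_r$ and $y'\notin\Lambda_r$. Then
$$\varphi_{p_c}(r)\ge1\qquad\text{and}\qquad\mathbb P_p[0\leftrightarrow\partial\Lambda_{k(r+1)}]\le\varphi_p(r)^k.\tag{2.2}$$

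4. *Two-arm bound* ([Cer15], in the form of [DKT20, Proposition 1]). There exists $\alpha\in(0,1)$ such that, for large $N$, two distinct clusters of $\Lambda_N$ meet both $\Lambda_{N^\alpha}$ and $\partial\Lambda_N$ with probability at most $N^{-\alpha}$. This is used only for the second item of Theorem 1.2.

### 2.2 Proofs of Lemmas 1.7 and 1.8

**Proof of Lemma 1.7.** Suppose that $|X_j-q_j|\le2K'n$ and set $u=q_{j+1}-X_j$. By symmetry, with probability at least $1/(2^dd!)$ the next step $x$ satisfies $\langle u,x\rangle\ge\|u\|\|x\|\ge n|u|/\sqrt d$. In all cases $|x|^2\le dK^2n^2$.

If $|u|<K'n$, then $|u-x|\le2K'n$. Otherwise, for a step as above,
$$|u-x|^2\le|u|^2-\frac{n|u|}{\sqrt d}\le\Big(|u|-\frac n{2\sqrt d}\Big)^2\le(2K'n)^2.$$
The lemma follows by induction on $j$. $\square$

**Proof of Lemma 1.8.** Sums over $\mathcal K$ run over the clusters. Let $M$ be the symmetric matrix with entries $\sqrt{\tau(x,y)}$. By (2.1),
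$$\mathbb E\sum_{\mathcal K}|\mathcal K|^3\le\sqrt8\operatorname{tr}M^3\le\sqrt8(\operatorname{tr}M^2)^{3/2}\le\sqrt8\,W^{3/2}.$$
Set $L=6\sqrt W/\sigma$ and $Z=\sum_{|\mathcal K|\le L}|\mathcal K\cap A||\mathcal K\cap B|$. Then
$$\mathbb E[Z]\ge\sigma W-\sqrt8\,W^{3/2}/L\ge\sigma W/2.$$
In $\mathbb E[Z^2]$, pairs of distinct clusters contribute at most $W^2$ by the BK inequality. The diagonal terms contribute at most $L^2W$. Since $\sigma\le1$, we get $\mathbb E[Z^2]\le37W^2/\sigma^2$. Cauchy–Schwarz gives $\mathbb P[Z>0]\ge\sigma^4/148$. $\square$

## 3 The gluing step: proof of Proposition 1.4

In this section and the next, the graph is finite and has maximal degree at most $3$. This is no restriction. Replace each vertex of degree $k\ge4$ by a path of $k$ vertices with edge parameters $1$, and attach one original edge to each of them. Place $a$, $b$, $h$ and $\mu$ on one copy of each vertex, and put all copies of the vertices of $S$ in $S$. Connection probabilities are unchanged, and the new graph has at most $|V|^2$ vertices.

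### 3.1 The exploration

Depth-first search was used by Gladkov [Gla24] to prove (2.1). A randomised version on graphs of degree three is used by Feng [Fen26]; see also [GLZ26, Section 2].

Give each vertex an independent uniform ordering of its edges, and start by discovering $a$. When a vertex $w$ is discovered, reveal its ordering and treat its edges in this order. An edge $wx$ is skipped if $x$ has already been discovered, and is *queried* otherwise. If it is queried and open, then $x$ is discovered as a child of $w$. The treatment of $w$ resumes once the search from $x$ is over.

This produces a tree rooted at $a$ that spans the cluster $\mathcal C$ of $a$. Write $w\preceq x$ if $w$ is an ancestor of $x$, possibly $x$ itself. Write $x\wedge y$ for the last common ancestor of $x$ and $y$. For $w\in\mathcal C$, define:

- $T_w$, the set of descendants of $w$, including $w$;
- $U_w$, the set of vertices not discovered before $w$, so that $w\in U_w$;
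- $\mathcal F_w$, the history at the moment $w$ is discovered, before its ordering is revealed;
- $u_w(y):=\mathbb P[y\in\mathcal C\mid\mathcal F_w]$.

If $w\notin\mathcal C$, then $\mathcal F_w$ is the whole history. We use two properties.

**(E1)** Given $\mathcal F_w$, the unqueried edges and the orderings on $U_w$ have their original law. No edge inside $U_w$ has been queried. The set $T_w$ is the cluster of $w$ in $U_w$, and the subtrees of the children of $w$ span the clusters of $T_w\setminus\{w\}$.

**(E2)** Given $\omega$ and the tree (without the order of the visits), the orderings at distinct vertices are independent. Any given child of $w$ is visited before the other children with probability at least $1/3$.

The first property is immediate. For the second, fix $\omega$. Prescribing the tree amounts to prescribing, for each $w$ and each cluster of $T_w\setminus\{w\}$, which open edge from $w$ to this cluster comes first. This is a product event over $w$. Putting a given tree edge first at $w$ has probability at least $1/3$. It fulfils the constraint for that edge's own cluster, and is independent of the constraints for the other clusters.

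Note also that $\mathcal F_w$ does not involve the orderings on $T_w$.

### 3.2 A switching identity

**Lemma 3.1.** *For all $x,y,g\in V$,*
$$\mathbb E\big[\mathbf 1_{x\in\mathcal C}\big(\tau(y,g)-\tau_{V\setminus\mathcal C}(y,g)\big)\big]=\mathbb E\big[\mathbf 1_{y,g\in\mathcal C}\,u_{y\wedge g}(x)\big].\tag{3.1}$$
*In particular,*
$$\tau(a,y)\tau(y,b)=\mathbb E\big[\mathbf 1_{y,b\in\mathcal C}\,u_{y\wedge b}(y)\big].\tag{3.2}$$

**Proof.** For $w\in\mathcal C$, set $\delta_w=\tau_{U_w}(y,g)-\tau_{U_w\setminus\{w\}}(y,g)$, and set $\delta_w=0$ otherwise. Removing the vertices in the order of their discovery gives
$$\tau(y,g)-\tau_{V\setminus\mathcal C}(y,g)=\sum_w\delta_w.$$
By (E1), $y$ and $g$ are connected in $U_w$ but not in $U_w\setminus\{w\}$ exactly when $y,g\in\mathcal C$ and $y\wedge g=w$. Thus $\delta_w=\mathbb P[y,g\in\mathcal C,\ y\wedge g=w\mid\mathcal F_w]$, and
$$\mathbb E[\mathbf 1_{x\in\mathcal C}\,\delta_w]=\mathbb E[u_w(x)\delta_w]=\mathbb E[u_w(x)\mathbf 1_{y,g\in\mathcal C,\ y\wedge g=w}].$$
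Summing over $w$ gives (3.1). For (3.2), take $x=y$ and $g=b$, and note that $\tau_{V\setminus\mathcal C}(y,b)=0$ when $y\in\mathcal C$. $\square$

### 3.3 An occupation time

Fix $b$ with $\tau(a,b)>0$. On $\{b\in\mathcal C\}$, let $a=w_0,\dots,w_\ell=b$ be the tree path to $b$. Call $y\in\mathcal C$ *late* if $y\preceq b$ or $y\in U_b$. Set
$$\rho_b(y):=\mathbb P[y\text{ is late}\mid\mathcal F_b],\qquad u_b^*(y):=\max\{u_w(y):w\preceq b,\ y\in U_w\}.$$
Both quantities are defined to be $0$ if $b\notin\mathcal C$.

Let $\mathbb Q=\mathbb P[\,\cdot\mid b\in\mathcal C]$; we use the same letter for expectations. Let $\mathcal G_k$ be the history at the discovery of $w_{\min(k,\ell)}$. These σ-algebras form a filtration. On $\{w_k=w\}$,
$$\mathbb Q[\,\cdot\mid\mathcal G_k]=\mathbb P[\,\cdot\mid\mathcal F_w,\ b\in T_w].\tag{3.3}$$

**Lemma 3.2.** *For every $y$,*
$$\mathbb E[u_b^*(y)^2]\le36\,\mathbb E[\rho_b(y)^2]\qquad\text{and}\qquad\tau(a,y)\tau(y,b)\le18\,\mathbb E[\rho_b(y)^2].$$

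**Proof.** A vertex $y\in\mathcal C$ is late if $y\wedge b\in\{y,b\}$. It is also late if the child of $y\wedge b$ leading to $b$ is visited first.

Suppose that $w_k=w$ and $y\in U_w$. Given $\mathcal F_w$, the events $\{y\in\mathcal C\}$ and $\{b\in T_w\}$ are increasing in the unqueried edges. By (3.3) and Harris' inequality, $\mathbb Q[y\in\mathcal C\mid\mathcal G_k]\ge u_w(y)$.

If $y\in\mathcal C\setminus T_w$, then $y$ is discovered after all of $T_w$, and so is late. If $y\in T_w$, then (E2) at $y\wedge b$ shows that it is late with conditional probability at least $1/3$. Therefore
$$u_w(y)\le3\,\mathbb Q[\rho_b(y)\mid\mathcal G_k].$$
Doob's $L^2$ maximal inequality gives the first bound.

For the second, the weight $u_{y\wedge b}(y)$ in (3.2) does not depend on the ordering at $y\wedge b$, given $\omega$ and the tree. By (E2),
$$\tau(a,y)\tau(y,b)\le3\,\mathbb E[\mathbf 1_{y\text{ late}}\,u_{y\wedge b}(y)]\le3\,\mathbb E[\rho_b(y)u_b^*(y)].$$
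Cauchy–Schwarz and the first bound conclude the proof. $\square$

The next lemma follows Gladkov's proof of (2.1), with one more copy of the configuration.

**Lemma 3.3.** *For all $x,y$, we have $\mathbb E[\rho_b(y)^2]\le2\tau(a,y)\tau(y,b)$ and*
$$\mathbb E[\rho_b(x)^2\rho_b(y)^2]\le64\,\tau(x,y)\big(\tau(a,x)\tau(y,b)+\tau(a,y)\tau(x,b)\big).$$

**Proof.** Stop the search when $b$ is discovered, or when it ends. Let $\omega^1,\dots,\omega^k$ agree with $\omega$ on the queried edges and be sampled independently elsewhere. Fix pairs of vertices $(x_i,y_i)$. Let $\mathcal D$ be the event that each $\omega^i$ contains an open path from $x_i$ to $y_i$, with no *queried* edge used by two of these paths. The decision-tree BK inequality of [Gla24] extends to $k$ copies:
$$\mathbb P[\mathcal D]\le\prod_i\tau(x_i,y_i).\tag{3.4}$$

To prove this, define $\mathcal D_t$ in the same way after $t$ queries. The right-hand side of (3.4) is $\mathbb P[\mathcal D_0]$. Let $e$ be the next queried edge, and fix all other edges in all copies. If the paths can avoid $e$, then both $\mathcal D_t$ and $\mathcal D_{t+1}$ occur. Otherwise, $\mathcal D_{t+1}$ requires $e$ to be open, and requires a choice of paths in which a single path, say the $i$-th, uses $e$. When such a choice exists, $\mathcal D_t$ occurs as soon as $e$ is open in the $i$-th copy, which has the same probability $p_e$. So $\mathbb P[\mathcal D_{t+1}]\le\mathbb P[\mathcal D_t]$, and (3.4) follows.

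Now condition on $\mathcal F_b$, with $b\in\mathcal C$. Let $r_i(y)$ be the conditional probability that $y$ is late and $y\wedge b=w_i$. On this event, the tree path from $w_i$ to $y$ consists of edges not queried before the discovery of $b$; we say that $y$ *attaches at $i$*. Write $r_I=\sum_{i\in I}r_i$, so that $r_{[0,\ell]}=\rho_b$. In each copy, the search is continued with independent orderings.

With probability at least $\rho_b(y)^2/2$, the vertex $y$ attaches at $i$ in $\omega^1$ and at $l$ in $\omega^2$, for some $i\le l$. Then $\mathcal D$ occurs for the pairs $(a,y)$ and $(y,b)$. This proves the first bound.

For the second, consider medians of $r_\cdot(x)$ and $r_\cdot(y)$, and let $j$ be the smaller one. Suppose that it is that of $x$. Then $r_{[0,j]}(x)\ge\rho_b(x)/2$ and $r_{[j,\ell]}(y)\ge\rho_b(y)/2$. For $i\le j\le l$, ask that

- $x$ attaches at $i$ in $\omega^1$;
- $x$ and $y$ are both joined to $\{w_i,\dots,w_l\}$ by open unqueried edges in $\omega^2$;
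- $y$ attaches at $l$ in $\omega^3$.

These events are disjoint for distinct $(i,l)$. Each implies $\mathcal D$ for the pairs $(a,x)$, $(x,y)$ and $(y,b)$. By Harris' inequality in $\omega^2$, their union has probability at least
$$\sum_{i\le j\le l}r_i(x)\,r_{[i,j]}(x)\,r_{[j,l]}(y)\,r_l(y)\ge\tfrac14r_{[0,j]}(x)^2r_{[j,\ell]}(y)^2\ge\tfrac1{64}\rho_b(x)^2\rho_b(y)^2.$$
In the other case, $x$ and $y$ are exchanged. Taking expectations and using (3.4) finishes the proof. $\square$

**Proof of Proposition 1.4.** If $\tau(a,b)=0$, the left-hand side vanishes by Harris' inequality. Otherwise, set $L=\sum_yh(y)\rho_b(y)^2$. This variable vanishes unless $b\in\mathcal C$, so
$$\mathbb E[L]^2\le\tau(a,b)\,\mathbb E[L^2].$$
Bounding $\mathbb E[L]$ below by Lemma 3.2 and $\mathbb E[L^2]$ above by Lemma 3.3 gives the result, with $C_1=18^2\cdot128$. $\square$

## 4 The maximum principle: proof of Proposition 1.6

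The argument has two parts. We first show that if $\tau(a,\mu)$ is much smaller than $\tau(a,b)$, then a cluster joining $a$ to $b$ is unlikely to cut a connection from a given $y\in S$ to $\mu$. We then contradict this at the vertex where the path from $a$ to $b$ meets $S$.

### 4.1 A four-point inequality

**Lemma 4.1.** *If $\tau(a,b)>0$, then for every $y$ and $\mu$,*
$$\mathbb E\big[\tau(y,\mu)-\tau_{V\setminus\mathcal C}(y,\mu)\,\big|\,b\in\mathcal C\big]\le96\log\Big(\frac e{\tau(a,b)}\Big)\sqrt{\frac{\tau(a,\mu)}{\tau(a,b)}\,\tau(y,b)\,\tau(y,\mu)}.$$

**Proof.** Fix $g$. On $\{y,g\in\mathcal C\}$, write $z=y\wedge g$. We first claim that
$$\mathbb E[\mathbf 1_{y,g\in\mathcal C}\,u_z(b)]\le4\,\mathbb E[\mathbf 1_{y,g\in\mathcal C}\,u_z^*(b)].\tag{4.1}$$

If $b\in U_z$ or $b\preceq z$, then $u_z(b)\le u^*_z(b)$. In the remaining case, $b\in\mathcal C$ and neither of $b,z$ is an ancestor of the other. By (E2) at $b\wedge z$, this case has probability at most
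$$3\,\mathbb P[y,g,b\in\mathcal C,\ b\in U_z\setminus T_z].$$

To bound this, fix a vertex $w$ with $b\in U_w$. Condition on $\mathcal F_w$ and on the edges of $U_w$ touching $T_w$; this determines whether $z=w$. For $b$ to lie in $\mathcal C\setminus T_w$, it must be joined to an ancestor of $w$ by open edges that were unqueried when $w$ was discovered and that do not touch $T_w$. This has conditional probability at most $u_w(b)\le u_w^*(b)$. Summing over $w$ proves (4.1).

The function $w\mapsto u^*_w(b)$ is non-decreasing along the branches of the tree. For $s\in(0,1)$, let $\mathcal W_s$ be the set of $\preceq$-minimal $w\in\mathcal C$ with $u_w^*(b)>s$. The event $\{w\in\mathcal W_s\}$ is $\mathcal F_w$-measurable, and the sets $T_w$ for $w\in\mathcal W_s$ are disjoint. By (E1),
$$\mathbb E\sum_{w\in\mathcal W_s}\tau_{U_w}(w,\mu)\le\tau(a,\mu),\qquad\mathbb E\sum_{w\in\mathcal W_s}\tau_{U_w}(w,y)=\mathbb P[u_y^*(b)>s].$$
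On $\{y\in\mathcal C\}$ we have $u_y^*(b)\ge u_a(b)=\tau(a,b)$. Lemmas 3.2 and 3.3, with $y$ and $b$ exchanged, therefore give
$$\mathbb P[u_y^*(b)>s]\le\frac{72\,\tau(a,b)\tau(b,y)}{\max(s,\tau(a,b))^2}.$$

The event $\{y,g\in\mathcal C,\ u_z^*(b)>s\}$ occurs exactly when $y,g\in T_w$ for some $w\in\mathcal W_s$. We apply (2.1) in $U_w$, and then Cauchy–Schwarz:
$$\begin{aligned}\sum_g\mu(g)\,\mathbb P[y,g\in\mathcal C,\ u_z^*(b)>s]&\le\sqrt8\;\mathbb E\sum_{w\in\mathcal W_s}\sum_g\mu(g)\sqrt{\tau_{U_w}(w,g)}\sqrt{\tau_{U_w}(w,y)\,\tau(y,g)}\\&\le\frac{24\sqrt{\tau(a,\mu)\tau(y,\mu)\tau(a,b)\tau(b,y)}}{\max(s,\tau(a,b))}.\end{aligned}$$
Integrate over $s\in(0,1)$, use (4.1) and (3.1) with $x=b$, and divide by $\tau(a,b)$. $\square$

### 4.2 Proof of Proposition 1.6

We work under $\mathbb Q$ and abbreviate $U_k=U_{w_k}$ and $T_k=T_{w_k}$. Let $\mathcal S$ be the event that the path $w_0,\dots,w_\ell$ meets $S$. Then
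$$\mathbb Q[\mathcal S]\ge\beta:=m/\tau(a,b)\ge m.$$
We may discard from $S$ the vertices $y$ with $\tau(y,b)=0$. Then $\tau(y,\mu)>0$ on $S$, and $\tau(a,\mu)>0$ by Harris' inequality. Set
$$\delta=\frac{24\,\tau(a,\mu)}m,\qquad\varepsilon=96\log\Big(\frac{24e|V|}m\Big)\sqrt\delta,\qquad I=\Big\lceil\log_2\frac{12|V|}m\Big\rceil.$$
We will prove that $2\varepsilon I\ge1/6$. This gives $\delta\ge c\log^{-4}(2|V|/m)$, as required.

**Step 1: good indices.** Call $k\le\ell$ *good* if
$$\tau_{U_k}(w_k,\mu)\le\delta\,\tau_{U_k}(w_k,b)\qquad\text{and}\qquad\tau_{U_k}(w_k,b)\ge\frac m{24|V|}.$$
Let $\mathcal W$ be the set of $\preceq$-minimal $w\in\mathcal C$ with $\tau_{U_w}(w,\mu)>\delta\,\tau_{U_w}(w,b)$. The $\mathbb P$-probability that $b$ descends from a vertex of $\mathcal W$ is
$$\mathbb E\sum_{w\in\mathcal W}\tau_{U_w}(w,b)\le\frac1\delta\,\mathbb E\sum_{w\in\mathcal W}\tau_{U_w}(w,\mu)\le\frac{\tau(a,\mu)}\delta=\frac m{24}.$$
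By a union bound over $w$, the $\mathbb P$-probability that $b$ descends from a vertex violating the second condition is also at most $m/24$. Hence all indices are good with $\mathbb Q$-probability at least $1-\beta/12$.

**Step 2: cutting the path into few intervals.** Fix $y\in S$. For $j\le\ell$, define
$$X_j=X_j(y):=\frac{\tau_{U_j}(y,\mu)-\tau_{U_j\setminus T_j}(y,\mu)}{\tau(y,\mu)}\ge0,$$
and set $X_j=0$ for $j>\ell$. Apply Lemma 4.1 in the graph induced by $U_j$, with root $w_j$. Together with (3.3) and the hypothesis $\tau(y,b)\le\tau(y,\mu)$, it gives
$$\mathbb Q[X_j\mid\mathcal G_j]\le\varepsilon\qquad\text{if $j$ is good.}\tag{4.2}$$

Define stopping times $\sigma_i=\sigma_i(y)$ as follows. Set $\sigma_0=0$. On $\{\sigma_i=j\}$, let $\sigma_{i+1}$ be the first $k\in(j,\ell]$ with $\mathbb Q[X_j\mid\mathcal G_k]>2\varepsilon$. If there is none, all later times are $\infty$.

If $\sigma_i$ is good, then (4.2) and the maximal inequality show that $\sigma_{i+1}<\infty$ with conditional probability at most $1/2$. Therefore
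$$\mathbb Q[\text{all indices are good and }\sigma_I(y)<\infty]\le2^{-I}\le\frac\beta{12|V|}.$$
Let $\mathcal E$ be the event that all indices are good and $\sigma_I(y)=\infty$ for every $y\in S$. It is $\mathcal F_b$-measurable, and
$$\mathbb Q[\mathcal E^c]\le\beta/6\le\mathbb Q[\mathcal S]/6.\tag{4.3}$$

**Step 3: a connection that has to be cut.** On $\mathcal S$, let $Y$ be the first vertex of the path that lies in $S$. Given $\omega$ and the orderings, sample a vertex $g$ and a configuration $\omega'$ with law
$$\frac{\mu(g)\,\mathbb P[\omega']\,\mathbf 1_{Y\leftrightarrow g\text{ in }\omega'}}{\tau(Y,\mu)}.$$
This law depends only on the tree.

Let $B_k=\{x\in\mathcal C:x\wedge b=w_k\}$, and let $B_k^+$ be the set of late vertices of $B_k$. Let $\mathcal A_k$ be the event that $\mathcal S$ occurs, $k\le\ell$, and $\omega'$ connects $Y$ to $g$ in $U_k$ but not in $U_k\setminus B_k^+$. Set $\mathcal A=\bigcup_k\mathcal A_k$. We claim that
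$$\mathbb Q[\mathcal A]\ge\mathbb Q[\mathcal S]/3.\tag{4.4}$$

Condition on $\omega$, the tree, $g$ and $\omega'$. Let $\nu$ be the first $k$ such that $\omega'$ does not connect $Y$ to $g$ in $U_k\setminus B_k$. It exists because $Y$ belongs to one of the $B_k$. Since $U_0=V$ and $U_{k+1}\supset U_k\setminus B_k$, the configuration $\omega'$ does connect $Y$ to $g$ in $U_\nu$.

The event $\{\nu=k\}$ depends only on the orderings at $w_0,\dots,w_{k-1}$. Moreover, $B_k^+=B_k$ if $k=\ell$, or if $w_{k+1}$ is the first child of $w_k$ to be visited. So (E2) gives (4.4).

**Step 4: each interval rarely cuts.** Condition on $\mathcal F_b$, and suppose that $\mathcal E\cap\mathcal S$ occurs. This fixes $y=Y$ and the times $\sigma_i(y)$. These times split $\{0,\dots,\ell\}$ into at most $I$ intervals $[\sigma_i,\sigma_{i+1})\cap[0,\ell]$. Let $[j,k]$ be one of them. By (4.2) if $k=j$, and by the definition of the stopping times otherwise,
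$$\mathbb Q[X_j\mid\mathcal G_k]\le2\varepsilon.\tag{4.5}$$

For $H\subset V$, set
$$\Phi(H):=\frac{\tau_{U_j}(y,\mu)-\tau_{U_k\setminus H}(y,\mu)}{\tau(y,\mu)},$$
which is increasing in $H$. For a set of edges $F$, let $H(F)$ be the set of vertices joined to $\{w_j,\dots,w_k\}$ by open edges of $F$ within $U_k\cup\{w_j,\dots,w_k\}$. Let $F_l$ be the set of edges still unqueried when $w_l$ is discovered, so that $F_\ell\subset F_k$.

For $l\in[j,k]$, we have $U_k\subset U_l\subset U_j$ and $B_l^+\subset H(F_\ell)$. So on $\mathcal A_l$, the configuration $\omega'$ connects $y$ to $g$ in $U_j$ but not in $U_k\setminus H(F_\ell)$. It follows that
$$\mathbb Q\Big[\bigcup_{l=j}^k\mathcal A_l\,\Big|\,\mathcal F_b\Big]\le\mathbb E[\Phi(H(F_\ell))\mid\mathcal F_b]\le\mathbb E[\Phi(H(F_k))\mid\mathcal F_{w_k}].$$
In the last two terms, $y$, $j$, $k$ and $w_k$ are frozen at their current values. Both are then expectations of the same increasing function, under independent percolation on $F_\ell$ and on the larger set $F_k$, respectively.

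Finally, $H(F_k)$ and $U_j\setminus U_k$ are both contained in $T_j$. Hence $U_j\setminus T_j\subset U_k\setminus H(F_k)$, and so $\Phi(H(F_k))\le X_j$. By Harris' inequality, (3.3) and (4.5),
$$\mathbb E[\Phi(H(F_k))\mid\mathcal F_{w_k}]\le\mathbb E[\Phi(H(F_k))\mid\mathcal F_{w_k},\ b\in T_{w_k}]\le\mathbb Q[X_j\mid\mathcal G_k]\le2\varepsilon.$$

Summing over the intervals gives $\mathbb Q[\mathcal A\cap\mathcal E]\le2\varepsilon I\,\mathbb Q[\mathcal S]$. On the other hand, (4.3) and (4.4) give $\mathbb Q[\mathcal A\cap\mathcal E]\ge\mathbb Q[\mathcal S]/6$. Thus $2\varepsilon I\ge1/6$. $\square$

## 5 First moment estimate: proof of Proposition 1.5

### 5.1 Reflections

**Lemma 5.1.** *Let $p\ge1/(4d)$, $r\ge1$, $z\in\Lambda_r$ and $\|x\|_1\le\|z\|$. If $0<m\le\tau_{\Lambda_r}(0,z)$, then*
$$\tau_{\Lambda_{Cr}}(0,x)\ge c\,m\,\log^{-C}(2r/m).$$

**Proof.** Say that $z\to z'$ is a *move* if $z'$ is a neighbour of $z$, or if $z'$ is the mirror image of $z$ in one of the hyperplanes
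$$\{y_i=t\}\ \text{ with }0\le t\le z_i,\qquad\qquad\{y_1-y_i=t\}\ \text{ with }i\neq1,\ 0\le t\le z_1-z_i,$$
where $t$ is an integer. We claim that for any move,
$$\tau_{\Lambda_{3r}}(0,z')\ge c\,m\log^{-4}(2r/m).\tag{5.1}$$

For a neighbour, this follows from Harris' inequality. For a reflection, let $V\subset\Lambda_{3r}$ be the union of $\Lambda_r$ and its mirror image, and let $S$ be the set of vertices of $V$ on the hyperplane. Every path from $0$ to $z$ meets $S$. By symmetry, $\tau_V(y,z)=\tau_V(y,z')$ for $y\in S$. Proposition 1.6 with $\mu=\mathbf 1_{\{z'\}}$ gives (5.1).

By lattice symmetry, we may assume that $x$ and $z$ have non-negative coordinates and that $z_1=\|z\|$. A coordinate can be lowered to any smaller non-negative value in at most two moves: a reflection, followed by a step to correct the parity.

First lower $z_2,\dots,z_d$ to $0$. Then, for $i=2,\dots,d$ in turn, reflect in $\{y_1-y_i=s-x_i\}$, where $s$ is the current first coordinate. This replaces the pair of coordinates $(s,0)$ by $(s-x_i,x_i)$. It is a move because $\|x\|_1\le z_1$. Finally, lower the first coordinate to $x_1$. We have reached $x$ in at most $3d$ moves, and iterating (5.1) proves the lemma. $\square$

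### 5.2 Proof of Proposition 1.5

Let $\theta=(\log n)^{-C_0}$, where $C_0$ will be chosen at the end, and let $n$ be large. The function
$$p\longmapsto\frac1{\chi(p)}\sum_{\|x\|>n}\tau(0,x)$$
is continuous on $[0,p_c)$ and tends to $1$ as $p\uparrow p_c$. By counting paths, it is at most $2^{-n}$ at $p=1/(4d)$. We may therefore fix $p\in(1/(4d),p_c)$ at which it equals $\theta$. Since $\theta\le1/2$, we have $\chi\le2|\Lambda_n|$.

Our goal is to show that
$$\sum_b\big(\tau(0,b)-\tau_{\Lambda_{Kn}}(0,b)\big)\le\theta\chi/2.\tag{5.2}$$
This implies $\sum_{\|x\|>n}\tau_{\Lambda_{Kn}}(0,x)\ge\theta\chi/2$, and hence the proposition with $C_2=C_0+1$.

**Reduction to a finite box.** Since $\sum_r\varphi_p(r)\le2d\chi$, some $r\le4d\chi$ satisfies $\varphi_p(r)\le1/2$. By (2.2), $\mathbb P[0\leftrightarrow\partial\Lambda_k]\le2e^{-ck/n^d}$ for all $k$. Set $N=n^{d+1}$ and $\eta=N^{-2d}$. For large $n$,
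$$\sum_x\big(\tau(0,x)-\tau_{\Lambda_N}(0,x)\big)\le\sum_{k\ge N}|\Lambda_k|\,\mathbb P[0\leftrightarrow\partial\Lambda_k]\le\eta.\tag{5.3}$$

Below, $\lambda=(\log n)^C$, with $C$ large but independent of $C_0$. Apply Lemma 5.1 with $r=N$ whenever $\tau_{\Lambda_N}(0,z)>\eta$. Together with (5.3), it gives
$$\tau(0,z)\le\lambda\,\tau(0,x)+2\eta\qquad\text{if }\|x\|_1\le\|z\|.$$
Averaging over $x\in\Lambda_{2s}\setminus\Lambda_s$, we find that for $s\ge1$,
$$\sup_{\|z\|\ge2ds}\tau(0,z)\le2\eta+C\lambda s^{-d}\sum_{s<\|x\|\le2s}\tau(0,x).\tag{5.4}$$

**Choice of a separating surface.** For $b\in\Lambda_N$, define
$$S_b=\begin{cases}\partial\Lambda_{16dn}&\text{if }\|b\|\le8dn,\\ \partial\Lambda_{4dn}&\text{otherwise,}\end{cases}\qquad\qquad M_b=\max_{y\in S_b}\tau(y,b).$$
The distance from $b$ to $S_b$ is at least $\frac12\max(\|b\|,8dn)$. For $s=2^in$, consider the vertices $b$ with $8ds\le\max(\|b\|,8dn)<16ds$. There are at most $Cs^d$ of them, and for each one $M_b$ is bounded by (5.4). Summing over $i\ge0$ gives
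$$\sum_{b\in\Lambda_N}M_b\le2\eta|\Lambda_N|+C\lambda\theta\chi.\tag{5.5}$$

**Application of the maximum principle.** Work in $V=\Lambda_{2N}$, with
$$\mu=\frac{4M_b}\chi\,\mathbf 1_{V\setminus\Lambda_n}.$$
For $y\in S_b$, we have $y+\Lambda_n\subset V\setminus\Lambda_n$ and $y+\Lambda_N\subset V$. By (5.3),
$$\tau_V(y,\mu)\ge\frac{4M_b}\chi\big((1-\theta)\chi-\eta\big)\ge M_b\ge\tau_V(y,b).$$
At the origin, in contrast, $\tau_V(0,\mu)\le4\theta M_b$.

A path from $0$ that avoids $S_b$ stays in $\Lambda_{Kn}$. Proposition 1.6 therefore gives
$$\tau_V(0,b)-\tau_{\Lambda_{Kn}}(0,b)\le\eta+\lambda\theta M_b.$$
Indeed, either the left-hand side is at most $\eta$, or we can take it as $m$, and the logarithm is then at most $C\log n$.

Sum over $b\in\Lambda_N$ and use (5.3) and (5.5). The left-hand side of (5.2) is at most
$$C\lambda^2\theta^2\chi+C\lambda N^{-d}.$$
Choose $C_0$ so that $C\lambda^2\theta\le1/4$ for large $n$. Since $\chi\ge1$, (5.2) follows. $\square$

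## 6 Applications of the maximum principle

**Proof of Theorem 1.2.** For the first item, let $r=\|x\|_1$. By (2.2), some $z\in\partial\Lambda_r$ satisfies $\tau_{\Lambda_r}(0,z)\ge cr^{1-d}$. Lemma 5.1 gives the result.

For the second item, we may assume that $\|z\|$ is large. The first item shows that $\tau(0,x)\ge c\|z\|^{-d}$. Set $N=\lceil\|z\|^{d/\alpha}\rceil$. If $0$ and $z$ are connected, but not inside $\Lambda_N$, then they belong to distinct clusters of $\Lambda_N$ that reach $\partial\Lambda_N$. The two-arm bound gives
$$\tau(0,z)\le\tau_{\Lambda_N}(0,z)+\|z\|^{-d}.$$
If $\tau_{\Lambda_N}(0,z)\le\|z\|^{-d}$, then $\tau(0,z)\le C\tau(0,x)$. Otherwise $\tau(0,z)\le2\tau_{\Lambda_N}(0,z)$, and we apply Lemma 5.1 with $r=N$ and $m=\tau_{\Lambda_N}(0,z)$. $\square$

**Proof of Theorem 1.3.** Replace each edge $x_0x_1$, of parameter $q$, by two edges in series of parameter $\sqrt q$. Let $S$ be the set of midpoints. Every path from $a_0$ to $b_1$ meets $S$. By symmetry, $\tau(y,b_1)=\tau(y,b_0)$ for $y\in S$. We conclude by applying Proposition 1.6 with $\mu=\mathbf 1_{\{b_0\}}$ to this graph, which has $3|V|$ vertices. $\square$

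## References

- [AD21] M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. *Ann. of Math.* 194 (2021).
- [BCKS99] C. Borgs, J. Chayes, H. Kesten and J. Spencer. Uniform boundedness of critical crossing probabilities implies hyperscaling. *Random Structures Algorithms* 15 (1999).
- [BD20] J. van den Berg and H. Don. A lower bound for point-to-point connection probabilities in critical percolation. arXiv:1912.10964.
- [BS17] D. Basu and A. Sapozhnikov. Crossing probabilities for critical Bernoulli percolation on slabs. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017).
- [Cer15] R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. *Ann. Probab.* 43 (2015).
- [CH20] S. Chatterjee and J. Hanson. Restricted percolation critical exponents in high dimensions. *Comm. Pure Appl. Math.* 73 (2020).
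- [DKT20] H. Duminil-Copin, G. Kozma and V. Tassion. Upper bounds on the percolation correlation length. arXiv:1902.03207.
- [DT16] H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343 (2016).
- [Fen26] Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674.
- [FH17] R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017).
- [Gla24] N. Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457.
- [GLZ26] H. Guo, X. Li and Y. Zeng. Quasi-multiplicativity and scaling relations in three-dimensional critical percolation. arXiv:2612.50439.
- [Gou26] J.-B. Gouéré. On the proof of the Kozma–Nitzan conjecture. arXiv:2610.30063.
- [GPZ25] N. Gladkov, I. Pak and A. Zimin. The bunkbed conjecture is false. *Proc. Natl. Acad. Sci. USA* 122 (2025).
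- [Gri99] G. Grimmett. *Percolation*, second edition. Springer, 1999.
- [KN24] G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.
- [MM77] A. Messager and S. Miracle-Solé. Correlation functions and boundary conditions in the Ising ferromagnet. *J. Stat. Phys.* 17 (1977).
- [NTW17] C. Newman, V. Tassion and W. Wu. Critical percolation and the minimal spanning tree in slabs. *Comm. Pure Appl. Math.* 70 (2017).
- [Rus78] L. Russo. A note on percolation. *Z. Wahrsch. Verw. Gebiete* 43 (1978).
- [SW78] P. Seymour and D. Welsh. Percolation probabilities on the square lattice. *Ann. Discrete Math.* 3 (1978).
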